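\documentclass[a4paper]{amsart}
\usepackage{amsthm,amssymb,amsmath,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\qq}{\mathsf{q}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\Cl}{\mathcal{C}^\alpha_{\mathrm{loc}}}
\newcommand{\eps}{\varepsilon}
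\newcommand{\les}{\lesssim}
\newcommand{\ue}{\underline{e}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\fl}{\lfloor\cdot/\eps\rfloor}

\title[Fluctuations for arbitrary i.i.d.\ conductances]{Fluctuations in stochastic homogenization for arbitrary i.i.d.\ conductances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study elliptic equations on $\Z^d$, $d\ge2$, with i.i.d.\ conductances in $[0,\infty)$, assuming only that the positive ones percolate. The rescaled corrector always converges to a generalized Gaussian free field. Solutions have Gaussian fluctuations at the central limit scale if and only if the total conductance $\mu$ at a vertex satisfies $\P(0<\mu<\sigma)=o(\sigma^{2d/(d+4)})$ as $\sigma\to0$. We also find the critical H\"older exponent for this convergence. The main tool is an annealed Calder\'on--Zygmund estimate, which we deduce from qualitative homogenization and independence.

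\bigskip

\noindent\textsc{MSC 2020:} 35B27, 60K37, 60K35, 60F05, 60G60.

\medskip

\noindent\textsc{Keywords:} stochastic homogenization, random conductance model, percolation, central limit theorem.
\end{abstract}
\maketitle

\section{Heuristics}\label{s:heu}

For uniformly elliptic i.i.d.\ conductances, Gu and Mourrat \cite{GM} showed that solutions fluctuate on large scales as if the homogenized coefficient were perturbed by a white noise. This section explains informally what should remain true without ellipticity. It is not used in the proofs.

\subsection{Extreme conductances and the noise}
Let $u$ and $v$ be the potentials created by two sources $f$ and $g$. If one conductance $a_e$ is replaced by $a_e'$, turning $u$ into $u'$, then $\sum gu$ changes by
\[
(a_e-a_e')\nabla u'(e)\nabla v(e)=\nabla u'(e)\,(a\nabla v)(e)-(a'\nabla u')(e)\,\nabla v(e).
\]
Each term is a voltage drop times a current. In dimension $d\ge2$, neither factor has a reason to be large. The drop across a poor conductor is at most the drop along a detour, and a very good conductor carries only the current that its surroundings deliver. So the white noise should survive however heavy the tails of $a_e$ and $a_e^{-1}$ are.

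\subsection{Traps}
This reasoning fails where the source acts. If the edges at a vertex $x$ have a small total conductance $\mu(x)$, a source at $x$ raises the potential there by about $1/\mu(x)$. For data varying on scale $\eps^{-1}$, such a trap contributes $\eps^{d+2}/\mu(x)$ to a macroscopic average of the rescaled solution. The Gaussian fluctuations have size $\eps^{d/2}$. They dominate when none of the $\eps^{-d}$ relevant vertices has $\mu(x)\les\eps^{d/2+2}$, which suggests the critical exponent $d/(d/2+2)=2d/(d+4)$. The corrector has no source term and should not feel the traps.

\section{Introduction}

\subsection{Main result}
Let $d\ge2$, and let $(a_e)$ be i.i.d.\ random variables in $[0,\infty)$ indexed by the nearest-neighbor edges of $\Z^d$. An edge is \emph{open} if $a_e>0$. Our only standing assumption is
\begin{equation}\label{e:super}
\P(a_e>0)>p_c(d),
\end{equation}
where $p_c(d)$ is the threshold for bond percolation. We write $\sC$ for the infinite open cluster, $|\cdot|$ for the sup norm on $\Z^d$, and
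\[
\nabla^*a\nabla w(x)=\sum_{y\sim x}a_{xy}(w(x)-w(y)),\qquad \mu(x)=\sum_{y\sim x}a_{xy}.
\]
For $x\in\sC$ set $[x]=x$. For $x\notin\sC$, let $[x]$ be the vertex of $\sC$ closest to the open cluster of $x$, with ties broken lexicographically.

Call $f\in C_c(\R^d)$ \emph{admissible} if $d\ge3$, or if $d=2$ and $\int f=0$. Let $f_\eps(x)$ be the mean of $f$ over $\eps(x+[0,1)^d)$. We consider
\begin{equation}\label{e:main}
\nabla^*a\nabla U(z)=\sum_{x:\,[x]=z}f_\eps(x)\qquad(z\in\sC).
\end{equation}
When all conductances are positive, this is simply $\nabla^*a\nabla U=f_\eps$ on $\Z^d$. We will see that \eqref{e:main} has a solution of finite energy, unique up to a constant. Set
\[
u_\eps(y)=\eps^2\,U([\lfloor y/\eps\rfloor])\qquad(y\in\R^d).
\]
For $d\ge3$, the constant is chosen so that $U$ vanishes at infinity. For $d=2$, we fix $g_0\in C_c^\infty(\R^2)$ with $\int g_0=1$, and normalize every field to have zero integral against $g_0$. Functions act on test functions by integration.

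For $\xi\in\R^d$, let $\psi_\xi$ be the harmonic coordinate of slope $\xi$, extended to $\Z^d$ by $\psi_\xi(x)=\psi_\xi([x])$. The \emph{corrector} is $\phi_\xi(x)=\psi_\xi(x)-\xi\cdot x$. For $d\ge3$ it has a stationary centered version, which we use. Let $\bar a>0$ be the homogenized coefficient, and let $\bar u_f$ solve $-\bar a\Delta\bar u_f=f$ with $\nabla\bar u_f\in L^2(\R^d)$. Let $W$ be the matrix-valued Gaussian white noise such that $W(\Theta)$ has variance $\int\Q(\Theta(y))\,dy$, where $\Q$ is the quadratic form \eqref{e:Q}. The limit fields solve
\[
-\bar a\Delta\sU=\nabla\cdot(W\nabla\bar u_f),\qquad -\bar a\Delta\Phi_\xi=\nabla\cdot(W\xi).
\]
That is, for admissible $g$,
\[
\sU(g)=-W(\nabla\bar u_f\otimes\nabla\bar u_g),\qquad \Phi_\xi(g)=-W(\xi\otimes\nabla\bar u_g).
\]
Finally, let $\Cl$ be the separable local H\"older space of \cite{FM}, and set
\begin{gather*}
\pp(\sigma)=\P(0<\mu(0)<\sigma),\qquad \gamma_*=\frac{2d}{d+4},\\
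\gamma_0=\sup\{\gamma:\pp(\sigma)=O(\sigma^\gamma)\text{ as }\sigma\to0\},\qquad
\alpha_0=2-\frac d2-\frac{d}{\gamma_0\wedge d}.
\end{gather*}

\begin{thm}\label{t:main}
Let $f$ be admissible.
\begin{enumerate}
\item Suppose that
\begin{equation}\label{e:T}
\pp(\sigma)=o(\sigma^{\gamma_*})\qquad(\sigma\to0).
\end{equation}
Then there are deterministic functions $\mathsf m_\eps$ such that $\sU_\eps:=\eps^{-d/2}(u_\eps-\mathsf m_\eps)$ satisfies $\sU_\eps(g)\Rightarrow\sU(g)$ for every admissible $g$. If moreover $\E[\mu(0)^{-1};\mu(0)>0]<\infty$, one can take $\mathsf m_\eps=\E[u_\eps]$.
\item Suppose that \eqref{e:T} fails, and let $g$ be admissible with $fg\not\equiv0$. Then there are no constants $c_\eps$ for which $\eps^{-d/2}u_\eps(g)-c_\eps$ converges in law to a random variable of finite variance.
\item If $\gamma_0>\gamma_*$, then $\sU_\eps$ converges in law to $\sU$ in $\Cl$ for every $\alpha<\alpha_0$. If $\gamma_*<\gamma_0<d$, $f\ne0$ and $\alpha>\alpha_0$, then no deterministic centering makes $\eps^{-d/2}u_\eps$ tight in $\Cl$.
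\end{enumerate}
\end{thm}

\begin{thm}\label{t:cor}
Under \eqref{e:super} alone, $\Phi_{\xi,\eps}:=\eps^{1-d/2}\phi_\xi(\fl)$ converges in law to $\Phi_\xi$ in $\Cl$ for every $\alpha<1-\frac d2$. Moreover, for every $q<\infty$,
\begin{equation}\label{e:growth}
\E\big[|\phi_\xi(x)-\phi_\xi(0)|^q\big]^{1/q}\le C_q|\xi|\times
\begin{cases}\log^{1/2}(2+|x|)&\text{if }d=2,\\ 1&\text{if }d\ge3.\end{cases}
\end{equation}
\end{thm}

\begin{rem}
No condition is placed on large conductances. If $a_e>0$ almost surely, \eqref{e:T} reads $\P(a_e<\sigma)=o(\sigma^{1/(d+4)})$. In that case, convergence holds in the whole range $\alpha<1-\frac d2$ of \cite{GM} exactly when $\E[a_e^{-\gamma}]<\infty$ for all $\gamma<\frac12$. If $\P(a_e=0)>0$, \eqref{e:T} reads $\P(0<a_e<\sigma)=o(\sigma^{\gamma_*})$. Supercritical Bernoulli percolation has $\gamma_0=\infty$. In \cite{GM}, $f$ and $g$ are sampled at lattice points instead of being averaged over cells; for $d\ge3$ our proofs apply to either choice.
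\end{rem}

\begin{rem}
The convergences hold jointly for finitely many $f$, $g$ and $\xi$, with the same $W$. Unless $a_e$ is deterministic, $\Q(\xi\otimes\xi)>0$ for all $\xi\ne0$, so the limits are non-trivial (Section~\ref{s:nondeg}). If $f$ and $g$ have disjoint supports, the convergence of $\sU_\eps(g)$ holds without \eqref{e:T} (Section~\ref{s:shallow}).
\end{rem}

\begin{rem}
We do not obtain rates of convergence, and we do not identify the limit when \eqref{e:T} fails. Nor do we treat the variant of \eqref{e:main} in which the part of the source outside $\sC$ is discarded.
\end{rem}

In Section~\ref{s:split} we write $u_\eps=v_\eps+\eps^2T_\eps(\fl)$, where $T_\eps$ is the local response of the traps. The two theorems follow from an analysis of $T_\eps$ and from the next two propositions, which require only \eqref{e:super}. Put $\mathscr V_\eps=\eps^{-d/2}(v_\eps-\E[v_\eps])$.

\begin{prop}\label{p:clt}
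For every admissible $g$, the variables $\mathscr V_\eps(g)$ and $\Phi_{\xi,\eps}(g)$ are bounded in $L^2$, and converge in law to $\sU(g)$ and $\Phi_\xi(g)$ respectively.
\end{prop}

\begin{prop}\label{p:tight}
The families $\mathscr V_\eps$ and $\Phi_{\xi,\eps}$ are tight in $\Cl$ for every $\alpha<1-\frac d2$.
\end{prop}

\subsection{Context}
The theorem of \cite{GM} concerns $d\ge3$ and uniformly elliptic conductances that are smooth functions of Gaussian variables. The corrector was treated in the same setting in \cite{MO,MN}. Duerinckx, Gloria and Otto \cite{DGO} covered all uniformly elliptic i.i.d.\ laws in $d\ge2$, with rates, and identified the homogenization commutator as the driving quantity. See \cite{AKM,GO} for coefficients with a finite range of dependence, and \cite{DO} for higher orders.

For degenerate laws, the quenched invariance principle holds under \eqref{e:super} alone \cite{ABDH}, but the finer theory has needed more. Large-scale regularity \cite{AD} and the bound \eqref{e:growth} \cite{Da} are known for conductances in $\{0\}\cup[\lambda,1]$, with stretched exponential moments. Log-normal coefficients are treated in \cite{CGQ}. Gloria and Qi \cite{GQ} prove \eqref{e:growth} when $a_e$ and $a_e^{-1}$ have moments of an order proportional to $q$. Berger and Biskup \cite{BB} conjectured that the corrector on the percolation cluster scales to a Gaussian free field. Theorem~\ref{t:cor} proves this with the generalized free field of \cite{MO,GM} as the limit. To our knowledge, neither theorem was known even for Bernoulli percolation. A sharp condition on the lower tail also governs spectral homogenization \cite{FHS}.

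Several ideas below are borrowed. The stationary martingale approximation of Section~\ref{s:clt} is that of Biskup, Salvi and Wolff \cite{BSW}, who needed a small ellipticity contrast to control fourth moments of gradients. The decomposition into a good cluster and finite holes comes from \cite{Ma,BP,ABDH}, and the block argument from \cite{AP}. Large-scale and annealed Calder\'on--Zygmund estimates were introduced in \cite{ADan} and \cite{DO}, where they rest on quantitative homogenization. Our proof is instead a perturbation argument in the manner of Meyers \cite{Me}, run at one large scale on which the operator is almost homogeneous. The view that ellipticity is restored by coarse-graining is developed in \cite{AK}. The main new ingredient is Lemma~\ref{l:dec}: the energy of a solution in a box is almost independent of the conductances in that box. Rare bad boxes can therefore be absorbed with no loss of integrability.

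\subsection{Organization of the paper}
Section~\ref{s:setup} describes the geometry of the network and constructs the objects above. Section~\ref{s:CZ} proves the Calder\'on--Zygmund estimate and a two-scale expansion. Proposition~\ref{p:clt} and \eqref{e:growth} are proved in Section~\ref{s:clt}, and parts (1) and (2) of Theorem~\ref{t:main} in Section~\ref{s:traps}. Section~\ref{s:tight} contains Proposition~\ref{p:tight} and part (3). Four auxiliary lemmas are proved in the appendix.

\section{Setup}\label{s:setup}

\subsection{Notation}
\begin{itemize}
\item $B_n(x)=\{y\in\Z^d:|y-x|\le n\}$ and $B_n=B_n(0)$. The edges of a set are those with both endpoints in it.
\item $\nabla_iw(x)=w(x+e_i)-w(x)$, and $\nabla^*$ is the adjoint of $\nabla$. Vector fields are identified with functions on edges: $F(e)=F_i(\ue)$ if $e=(\ue,\ue+e_i)$. We set $\D w=|\nabla w|+|a\nabla w|$.
\item $\cE(v,w)=\sum_ea_e\nabla v(e)\nabla w(e)$ and $\cE(w)=\cE(w,w)$. In $\cE(w;B)$, the sum is restricted to the edges of $B$.
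\item $\av{F}_{p,B}=(|B|^{-1}\sum_B|F|^p)^{1/p}$, and $A_mF(x)$ is the mean of $F$ over $B_m(x)$.
\item $\|\cdot\|_q$ is the norm of $L^q(\P)$, and $\|F\|_{p,q}=(\sum_x\|F(x)\|_q^p)^{1/p}$.
\item $\omega(x)=(1+|x|)^{-d-1}$. Convolution with $\omega$ is bounded on each $\ell^p$, and $\omega*\omega\les\omega$.
\item The exponents $s<2<\bar s$ are given by $\frac1s=\frac12+\frac1{4d}$ and $\frac1{\bar s}=\frac12-\frac1{4d}$. We set
\[
E_n(w;x)=\big(n^{-d}\cE(w;B_n(x))\big)^{1/2},\qquad
N_n(w;x)=\av{\D w+n|\nabla^*a\nabla w|}_{s,B_n(x)}.
\]
\item A prime marks an object computed in a second environment $a'$.
\item Constants $c$, $C$ and those implicit in $\les$ may depend on $d$, the law of $a_e$, integrability exponents and fixed test functions. They never depend on positions or scales unless indicated.
\end{itemize}

\subsection{Skeleton and pockets}
Let $b\in(0,1)$. The \emph{type} of an edge is \emph{closed}, \emph{weak}, \emph{regular} or \emph{strong} according to whether $a_e$ lies in $\{0\}$, $(0,b)$, $[b,1/b]$ or $(1/b,\infty)$. The types generate a $\sigma$-field $\cT$. For small $b$, the regular edges have a unique infinite cluster $\sS$, the \emph{skeleton}. Its regular edges are called \emph{sound}. A \emph{pocket} is a connected component of the graph on $\Z^d$ formed by the open edges that are not sound. A \emph{hole} is a component of $\sC\setminus\sS$ for the open edges. Every finite open cluster is a pocket. Every hole lies in a pocket, together with the open edges that touch it.

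\begin{lem}\label{l:geo}
For small enough $b$, fixed from now on, there is a stationary $\cT$-measurable field $R(x)\in\{2^k:k\ge6\}$ with the following properties.
\begin{enumerate}
\item[(a)] The event $\{R(x)=2^k\}$ is contained in an event $\mathsf B_k(x)$, stationary in $x$ and determined by the edges of $B_{2^k}(x)$, with $\P(\mathsf B_k(x))\le C\exp(-c2^k)$.
\item[(b)] If $|y-x|\le1$, the pockets of $y$ and $[y]$ lie in $B_{R(x)/8}(x)$. Any two vertices of $\sS\cap B_{R(x)/8}(x)$ are joined by a regular path in $B_{R(x)}(x)$. The set $O(x)$ of those $y$ for which $[y]$ is in the pocket of $[x]$ lies in $B_{R(x)}(x)$.
\item[(c)] Let $\bar R=R\vee R'$. If $a$ and $a'$ have the same types on the edges of $B_{\bar R(x)}(x)$, then $O(x)=O'(x)$. For $y\in O(x)\cup B_1(x)$, they also have the same $[y]$ and the same hole containing $[y]$, if there is one.
\end{enumerate}
\end{lem}

The proof is in the appendix. Let $\pi(x)$ be the lexicographically first vertex of the pocket of $x$. Then $\pi$ changes only across closed or sound edges.

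Let $\nu_x$ be the law of the first point of $\sS$ hit by the random walk with conductances $a$ started at $[x]$, and set $Mw(x)=\sum_y\nu_x(y)w(y)$. Thus $Mw$ agrees with $w$ on $\sS$, is harmonic in the holes, and is constant on finite clusters. For $|y-x|\le1$, the measure $\nu_y$ is carried by $\sS\cap B_{R(x)/8}(x)$, and $\nu_y=\nu_y'$ if $a=a'$ on the edges of $B_{\bar R(x)}(x)$.

The next lemma replaces ellipticity. Write $\rr(w;x)=R(x)^d\,\cE(w;B_{R(x)}(x))^{1/2}$.

\begin{lem}\label{l:ell}
For every $w:\Z^d\to\R$,
\[
|\nabla Mw(x)|\les\rr(w;x),\qquad |a\nabla w(x)|\les\rr(w;x)+\sum_{B_{R(x)}(x)}|\nabla^*a\nabla w|.
\]
\end{lem}

\begin{proof}
The first bound follows by summing $\nabla w$ along the regular paths of Lemma~\ref{l:geo}(b). The second is clear for a closed or sound edge. Any other edge at $x$ joins it to a vertex $y$ of its pocket $P$, and we may assume $w(x)>w(y)$. The sum of $\nabla^*a\nabla w$ over $P^+=\{z\in P:w(z)\ge w(x)\}$ is the total current leaving $P^+$. The currents from $P^+$ to $P\setminus P^+$ are non-negative, and include the one to be estimated. All other open edges leaving $P^+$ are sound, and their currents add up to at most $C\rr(w;x)$.
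\end{proof}

Splitting according to the value of $R$ and using H\"older's inequality with $\frac1s=\frac12+\frac1{4d}$, we get, for any random $w$,
\begin{align}
\|\rr(w;x)\|_s&\les\sum_k\exp(-c2^k)\,\E\big[\cE(w;B_{2^k}(x))\big]^{1/2},\label{e:r1}\\
\av{\rr(w;\cdot)}_{s,B_n(x)}&\les\sum_k4^{kd}X_{k,n}(x)\,E_{n+2^k}(w;x).\label{e:r2}
\end{align}
Here $X_{k,n}(x)=\av{\1_{\mathsf B_k}}_{4d,B_n(x)}$ is determined by the edges of $B_{n+2^k}(x)$, and $\|X_{k,n}(x)\|_q\les\exp(-c2^k)$ for each $q<\infty$.

\subsection{Correctors and asymptotic variance}
We need a div--curl lemma below the exponent $2$. It is proved in the appendix.

\begin{lem}\label{l:dc}
Suppose that $\av{|\nabla w_m|+|J_m|+m|\nabla^*J_m|}_{s,B_{2m}}$ is bounded as $m\to\infty$, and that $\nabla w_m(\lfloor m\,\cdot\rfloor)$ and $J_m(\lfloor m\,\cdot\rfloor)$ converge weakly in $L^s((-2,2)^d)$ to $P$ and $J$. If $P$ or $J$ is constant, then $(\nabla w_m\cdot J_m)(\lfloor m\,\cdot\rfloor)\to P\cdot J$ in the sense of distributions.
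\end{lem}

\begin{lem}\label{l:psi}
There are $\bar a>0$ and functions $\psi_\xi=M\psi_\xi$, linear in $\xi$, such that $\nabla^*a\nabla\psi_\xi=0$, $\nabla\psi_\xi$ is stationary, $\D\psi_\xi(0)\in L^s$, and
\[
\E[\nabla\psi_\xi]=\xi,\qquad \E[a\nabla\psi_\xi]=\bar a\xi,\qquad \E[\nabla\psi_\xi\cdot a\nabla\psi_\xi]=\bar a\sum_i\xi_i^2.
\]
\end{lem}

\begin{proof}
Minimize $\E[\nabla w\cdot a\nabla w(0)]$ over $w(x)=\xi\cdot x+\varphi(x)$, with $\varphi$ stationary and square integrable. The choice $w=\xi\cdot\pi$ shows that the infimum is finite. It is a quadratic form in $\xi$ with the symmetries of the lattice, so it equals $\bar a\sum_i\xi_i^2$ for some $\bar a\ge0$. Along a minimizing sequence, $\sqrt a\nabla w_n$ converges in $L^2$ to a field $\zeta$ that is linear in $\xi$. By Lemma~\ref{l:ell} and \eqref{e:r1}, $\nabla Mw_n$ converges in $L^s$ to a stationary gradient $\nabla\psi_\xi$, and $\psi_\xi=M\psi_\xi$. Its mean is $\xi$, since $Mw_n(x)-\xi\cdot x$ is stationary and integrable.

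Variations by bounded $\varphi$ vanishing where $\mu$ is large give $\nabla^*(\sqrt a\zeta)=0$. On each open cluster, $\zeta/\sqrt a$ is therefore the gradient of a harmonic function. That function is constant on finite clusters. On $\sC$ it agrees with $\psi_\xi$ up to a constant, because it does so on $\sS$ and both are harmonic in the holes. Hence $\zeta=\sqrt a\nabla\psi_\xi$.

Lemma~\ref{l:ell} and \eqref{e:r1} now give $|\xi|\le\|\D\psi_\xi(0)\|_s\les\bar a^{1/2}|\xi|$, so $\bar a>0$. Finally, the ergodic theorem and Lemma~\ref{l:dc} give $\E[\nabla\psi_{e_i}\cdot a\nabla\psi_\xi]=e_i\cdot\E[a\nabla\psi_\xi]$, and the left side is $\bar a\xi_i$ by polarization.
\end{proof}

We write $\psi_i=\psi_{e_i}$. Order the edges $(x,x+e_i)$ lexicographically in $(x,i)$, and let $\cF_{\le e}$ and $\cF_{<e}$ be generated by the conductances up to $e$ and before $e$. Given $e$, let $a'$ be obtained by resampling $a_e$ independently. For random functions $u$ and $v$, set
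\[
\cB_e(u,v)=\tfrac12(a_e-a_e')\big(\nabla u'(e)\nabla v(e)+\nabla u(e)\nabla v'(e)\big).
\]
Expanding the first factor shows that
\begin{equation}\label{e:B}
|\cB_e(u,v)|\les\big((\D u)'\,\D v+\D u\,(\D v)'\big)(\ue).
\end{equation}
We will prove that $\D\psi_i(0)$ has moments of all orders. We can then define
\begin{equation}\label{e:Q}
Z_{ij}(e)=\E[\cB_e(\psi_i,\psi_j)\mid\cF_{\le e}],\qquad \Q(\Theta)=\sum_{e:\,\ue=0}\E\big[(\Theta:Z(e))^2\big].
\end{equation}
The field $Z$ is stationary. Exchanging $a_e$ and $a_e'$ changes the sign of $\cB_e$, so $\E[Z(e)\mid\cF_{<e}]=0$.

\subsection{Splitting the solution}\label{s:split}
For a deterministic vector field $H\in\ell^2$, let $L_H(w)=\sum_xH(x)\cdot\nabla Mw(x)$.

\begin{lem}\label{l:uH}
Almost surely there is a function $u_H=Mu_H$ of finite energy, unique up to a constant, such that $\cE(u_H,w)=L_H(w)$ for all $w$ of finite energy. It satisfies
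\[
\nabla^*a\nabla u_H=\rho_H=\nabla^*\tilde H,\qquad \rho_H:=\sum_x\nabla^*H(x)\,\nu_x,
\]
for a random vector field $\tilde H$. For $2\le q<\infty$,
\[
\|\cE(u_H)^{1/2}\|_q\les\|H\|_{\ell^2},\quad \|\tilde H(x)\|_q\les\omega*|H|(x),\quad \|\rho_H(x)\|_q\les\omega*|\nabla^*H|(x).
\]
\end{lem}

\begin{proof}
Let $H^\sharp(y)=\sum_x|H(x)|R(x)^d\1_{|x-y|\le R(x)}$, so that $\|H^\sharp(y)\|_q\les\omega*|H|(y)$. By Lemma~\ref{l:ell}, $|L_H(w)|\les\|H^\sharp\|_{\ell^2}\cE(w)^{1/2}$. The Riesz theorem gives a solution and the energy bound. Testing with indicators of vertices gives the equation. In particular the solution is harmonic off $\sS$, and $u_H=Mu_H$ for the right choice of constants on finite clusters. To construct $\tilde H$, write $\nu_{x+e_i}-\nu_x$ as the divergence of a flow bounded by $1$ and supported in $B_{R(x)}(x)$, and sum these flows with weights $H_i(x)$. Then $|\tilde H|\les H^\sharp$. The bound on $\rho_H$ is immediate.
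\end{proof}

For admissible $f$, put $H^f_\eps=\eps\nabla(\nabla^*\nabla)^{-1}f_\eps$. By the asymptotics of the lattice Green function \cite[Chapter~4]{LL}, $|H^f_\eps(x)|\les(1+\eps|x|)^{-(d-1)\vee2}$, and for $2\le p<\infty$,
\begin{equation}\label{e:H}
H^f_\eps(\fl)\to\bar a\nabla\bar u_f\ \text{ in }L^p(\R^d),\qquad \|\nabla^*H_\eps^f\|_{\ell^p}\les\eps^{1-d/p}.
\end{equation}
Let $\Gamma(x,y)$ be the value at $([x],[y])$ of the Green function of $\nabla^*a\nabla$ on $\sC$ with Dirichlet condition on $\sS$. It vanishes unless $[x]$ and $[y]$ are in the same hole. Set
\[
T_\eps(x)=\sum_y\Gamma(x,y)f_\eps(y),\qquad v_\eps=\eps\,u_{H^f_\eps}(\fl).
\]
The function $T_\eps$ has finite support, and for every $w$,
\[
\cE(T_\eps,w)=\cE(T_\eps,w-Mw)=\sum_xf_\eps(x)\big(w([x])-Mw(x)\big).
\]
Hence $U=\eps^{-1}u_{H^f_\eps}+T_\eps$ solves \eqref{e:main}. Uniqueness is part of Lemma~\ref{l:screen} below. We thus have $u_\eps=v_\eps+\eps^2T_\eps(\fl)$.

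Proposition~\ref{p:CZ} will show that $\nabla u_H\in\ell^2$. For $d\ge3$, the Sobolev inequality then shows that $u_H$ has a limit at infinity, which we set to zero. In all dimensions, for admissible $g$,
\begin{equation}\label{e:pair}
v_\eps(g)=\eps^d\sum_xH^g_\eps\cdot\nabla u_{H^f_\eps}.
\end{equation}

\section{Decoupling, Calder\'on--Zygmund estimate, and two-scale expansion}\label{s:CZ}

\begin{prop}\label{p:CZ}
For $2\le p,q<\infty$ and deterministic $H\in\ell^2$, we have $\|\D u_H\|_{p,q}\les\|H\|_{\ell^p}$.
\end{prop}

\subsection{Homogenization at one scale}
Let $\delta_m(x)$ be the least $\delta$ such that, for all $w:\Z^d\to\R$,
\begin{equation}\label{e:delta}
|A_m(a\nabla w-\bar a\nabla w)(x)|\le\delta\,N_{2m}(w;x).
\end{equation}
It is bounded by a constant, and is determined by the edges of $B_{2m+1}(x)$.

\begin{lem}\label{l:delta}
As $m\to\infty$, $\delta_m(0)\to0$ almost surely, and hence in every $L^q$ with $q<\infty$.
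\end{lem}

\begin{proof}
By the ergodic theorem, almost surely the rescalings of $\nabla\psi_i$ and $a\nabla\psi_i$ converge weakly in $L^s_{\mathrm{loc}}$ to $e_i$ and $\bar ae_i$. Fix such an environment and any $w_m$ with $N_{2m}(w_m;0)=1$. Along subsequences, the rescalings of $\nabla w_m$ and $a\nabla w_m$ have weak limits $P$ and $J$. Lemma~\ref{l:dc}, applied to both sides of $\nabla\psi_i\cdot a\nabla w_m=\nabla w_m\cdot a\nabla\psi_i$, gives $J=\bar aP$. So the left side of \eqref{e:delta} tends to zero for $w=w_m$ and $x=0$.
\end{proof}

We also use a deterministic Caccioppoli inequality, proved in the appendix.

\begin{lem}\label{l:cacc}
For integers $K,m\ge1$, $\ell=Km$, and every $w$,
\[
E_\ell(w;x)\les K^{-1/4}N_{4\ell}(w;x)+K^{1/4}\av{\nabla A_mw}_{s,B_{3\ell}(x)}.
\]
\end{lem}

\subsection{Decoupling}
Let $\bA_n$ be the set of edges of $B_{4n}$ that are not edges of $B_n$, and let $\kappa\ge1$. We say that $\bA_n$ is \emph{$\kappa$-screening} if, for every $w$, there is a function $\hat w$ that is constant on $B_n$, equals $w$ outside $B_{4n-1}$, and satisfies $\cE(\hat w;\bA_n)\le\kappa\,\cE(w;\bA_n)$. This event depends only on the conductances in $\bA_n$. The following is proved in the appendix.

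\begin{lem}\label{l:screen}
For every $\theta>0$ there are $\kappa$ and $n_0$ such that, for $n\ge n_0$, $\bA_n$ is $\kappa$-screening with probability at least $1-\theta$. Almost surely, every harmonic function of finite energy on $\sC$ is constant.
\end{lem}

\begin{lem}[decoupling]\label{l:dec}
Let $2\le q<\infty$. There is $n_0$ such that, if $n\ge n_0$ and $Y$ is determined by the edges of $B_n(x)$, then
\[
\|Y E_n(u_H;x)\|_q\les\|Y\|_{2q}\Big(\sum_{j\ge1}2^{-j}\|E_{4^jn}(u_H;x)\|_q+n^{d+1}\,\omega*|H|(x)\Big).
\]
\end{lem}

\begin{proof}
Take $x=0$, $u=u_H$ and $L=L_H$.

\emph{Step 1.} Let $a'$ be obtained by resampling all edges of $B_n$. We claim that, if $\bA_n$ is $\kappa$-screening, then
\begin{equation}\label{e:comp}
\cE(u;B_n)^{1/2}\le2\sqrt\kappa\;\cE'(u';B_{4n})^{1/2}+D_n,
\end{equation}
where
\[
D_n=C\sqrt\kappa\sum_y|H(y)|\,\bar R(y)^d\,\1_{|y|\le4n+\bar R(y)}.
\]
Let $h=\widehat{u'}$ and $z=u-h$. The equations for $u$ and $u'$ give
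\[
\cE(z)=\big(\cE'(u',\hat z)-\cE(h,z)\big)+L(z-\hat z)+(L-L')(\hat z).
\]
In the first bracket, the edges of $B_n$ do not contribute, and the contributions of edges outside $B_{4n}$ cancel. On $\bA_n$ we have $a=a'$. So the bracket is at most $2\sqrt\kappa\,\cE(u';\bA_n)^{1/2}\cE(z)^{1/2}$.

The fields $\nabla M(z-\hat z)$ and $\nabla M\hat z-\nabla M'\hat z$ vanish at $y$ unless $|y|\le4n+\bar R(y)$. Moreover $\cE'(\hat z)=\cE(\hat z)\le\kappa\,\cE(z)$. By Lemma~\ref{l:ell}, the last two terms are at most $D_n\cE(z)^{1/2}$ in total. This bounds $\cE(z)^{1/2}$ by the right side of \eqref{e:comp}. Since $\nabla z=\nabla u$ on the edges of $B_n$, the claim follows. Note that $\|D_n\|_{2q}\les\sqrt\kappa\,n^{d+1}\omega*|H|(0)$.

\emph{Step 2.} Choose $\theta$ with $\theta^{1/(2q)}=4^{-d-2}$, and take $\kappa$ and $n_0$ from Lemma~\ref{l:screen}. The edge sets $\bA_{4^jn}$, $j\ge0$, are disjoint from each other and from the edges of $B_n$. Let $\mathsf j$ be the first $j$ for which $\bA_{4^jn}$ is $\kappa$-screening, and let $Y_j=|Y|\1_{\mathsf j\ge j}$. Then $Y_j$ is determined by the edges of $B_{4^jn}$, and $\|Y_j\|_{2q}\le4^{-(d+2)j}\|Y\|_{2q}$ by independence.

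On $\{\mathsf j=j\}$, apply \eqref{e:comp} at scale $4^jn$. The resampled environment has the law of $a$ and is independent of $Y_j$. Therefore
\[
\|YE_n(u;0)\|_q\les\sum_{j\ge0}\|Y_j\|_{2q}\big(2^{jd}\|E_{4^{j+1}n}(u;0)\|_q+\|D_{4^jn}\|_{2q}\big),
\]
which gives the result.
\end{proof}

\subsection{Proof of Proposition~\ref{p:CZ}}
Write $u=u_H$, $E_n=E_n(u;\cdot)$, $N_n=N_n(u;\cdot)$ and $\Xi=a\nabla u-\bar a\nabla u$. To be sure that the term we absorb is finite, we use the norms
\[
\tn{F}=\inf\{\|F_1\|_{p,q}+t\|F_2\|_{q,q}:F=F_1+F_2\},\qquad t\ge1.
\]
All constants will be independent of $t$. These norms are monotone in the function $x\mapsto\|F(x)\|_q$. Since $p,q\ge2$, the map $F\mapsto\av{F}_{2,B_n(\cdot)}$ does not increase them. In particular,
\begin{equation}\label{e:mono}
\tn{E_{n_1}}\les\tn{E_n}\qquad(n_1\ge n),
\end{equation}
because $E_{n_1}(x)\les\av{E_n}_{2,B_{n_1}(x)}$. Also $\|E_n\|_{q,q}\les\|\cE(u)^{1/2}\|_q<\infty$.

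\emph{Step 1.} Let $n\ge n_0$, and let $Y$ be a stationary field with $Y(x)$ determined by the edges of $B_{n+1}(x)$. Then
\begin{equation}\label{e:step1}
\tn{YN_n}\les\|Y(0)\|_{4q}\big(\tn{E_n}+n^{d+1}\|H\|_{\ell^p}\big).
\end{equation}
Indeed, by Lemma~\ref{l:ell} and \eqref{e:r2}, $N_n\les\sum_k4^{kd}X_{k,n}E_{n+2^k}$ up to terms involving $\rho_H$. By Lemma~\ref{l:uH}, those terms have $\|\cdot\|_{p,2q}$ norm at most $Cn\|H\|_{\ell^p}$. To the $k$-th summand, apply Lemma~\ref{l:dec} at scale $n+2^k$ with the variable $YX_{k,n}$, and then \eqref{e:mono}. The sum over $k$ converges because $\|X_{k,n}\|_{4q}\les\exp(-c2^k)$.

The same argument applies with $\|\cdot\|_{q,q}$ in place of $\tn{\cdot}$. With $Y=1$, it shows that $\D u\in\ell^q$ almost surely.

\emph{Step 2.} Let $\mathcal P$ be the orthogonal projection of $\ell^2(\Z^d;\R^d)$ onto gradient fields. It is a convolution whose kernel is $O(|x|^{-d})$, with differences $O(|x|^{-d-1})$ \cite{LL}. By the vector-valued Calder\'on--Zygmund theorem \cite{BCP}, it is bounded on $\ell^p(\Z^d;L^q(\P))$ for all $1<p,q<\infty$, and hence for $\tn{\cdot}$.

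We have $\bar a\nabla^*\nabla A_mu=\nabla^*A_m(\tilde H-\Xi)$. A field in $\ell^q$ with no curl and no divergence vanishes, so $\bar a\nabla A_mu=\mathcal PA_m(\tilde H-\Xi)$. By \eqref{e:delta}, \eqref{e:step1} and \eqref{e:mono}, for $m\ge n_0$,
\[
\tn{\nabla A_mu}\les\|H\|_{\ell^p}+\tn{\delta_mN_{2m}}\les\|\delta_m(0)\|_{4q}\tn{E_m}+m^{d+1}\|H\|_{\ell^p}.
\]

\emph{Step 3.} Let $\ell=Km$, so that $E_m\le K^{d/2}E_\ell$. Lemma~\ref{l:cacc} and the first two steps give
\[
\tn{E_\ell}\le C\big(K^{-1/4}+K^{1/4+d/2}\|\delta_m(0)\|_{4q}\big)\tn{E_\ell}+C(K,m)\|H\|_{\ell^p},
\]
where the first constant does not depend on $K$ or $m$. Choose $K$ large, and then $m$ large by Lemma~\ref{l:delta}, so that the first term can be absorbed. With $\ell$ now fixed, \eqref{e:step1} yields $\tn{\D u}\les\tn{N_\ell}\les\|H\|_{\ell^p}$. We conclude by letting $t\to\infty$ and using Fatou's lemma.\qed

\subsection{Two-scale expansion}
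Given $H$, define the error
\[
V_H(x)=\D(u_H-\psi_{\xi})(x)\quad\text{evaluated at }\xi=H(x)/\bar a.
\]

\begin{prop}\label{p:2s}
Let $2\le p,q<\infty$.
\begin{enumerate}
\item We have $\|\D\psi_\xi(0)\|_q\les|\xi|$.
\item If $H_\eps\in\ell^2$ and $H_\eps(\fl)$ converges in $L^p(\R^d)$ to a gradient, then $\eps^{d/p}\|V_{H_\eps}\|_{p,q}\to0$.
\item For each $\xi$, there are finitely supported $H_n$ with $\sup|\nabla^*H_n|\to0$ and $\omega*\|\D(u_{H_n}-\psi_\xi)\|_q\to0$ pointwise.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1.} Let $\varphi\in C_c^\infty(\R^d)$, $h=\eps^{-1}\varphi(\eps\,\cdot)$, $\zeta=\nabla h$, $H=\bar a\zeta$ and $u=u_H$. The field $\zeta$ is bounded and supported on $O(\eps^{-d})$ vertices, and $|\nabla\zeta|\les\eps$. We claim that
\begin{equation}\label{e:energy}
\eps^d\,\E\sum_x\Big|\sqrt a\Big(\nabla u-\sum_i\zeta_i\nabla\psi_i\Big)\Big|^2\to0.
\end{equation}
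Let $J_i=a\nabla\psi_i-\bar ae_i$. With the Euclidean norm in \eqref{e:energy}, and since $\cE(u)=\bar a\sum\zeta\cdot\nabla u$, the expectation equals
\begin{equation}\label{e:expand}
\bar a\,\E\sum_x\zeta\cdot(\zeta-\nabla u)-2\sum_i\E\sum_x\zeta_i\nabla u\cdot J_i.
\end{equation}
For the first term, the equation and the bound $|Mh-h|\les R$ give
\[
\E\sum_x\zeta\cdot a\nabla u=\E\sum_x(\nabla^*H)\,Mh=\bar a\sum_x\zeta\cdot\zeta+O(\eps^{1-d}).
\]
It remains to bound $\sum\zeta\cdot\Xi=\sum(\zeta-A_m\zeta)\cdot\Xi+\sum\zeta\cdot A_m\Xi$, with $\Xi$ as above. By \eqref{e:delta}, Lemma~\ref{l:uH} and Proposition~\ref{p:CZ}, its $L^1$ norm is at most $C\eps^{-d}(m\eps+\|\delta_m(0)\|_2)$.

For the second term, write
\[
\sum_x\zeta_i\nabla u\cdot J_i=\sum_x\zeta_i\nabla u\cdot A_mJ_i+\sum_x\big(\zeta_i\nabla u-A_m(\zeta_i\nabla u)\big)\cdot J_i.
\]
The last bracket equals $\nabla(\zeta_i(u-A_mu))$, up to an error bounded at $x$ by $C(m)\eps\sum_{B_{m+1}(x)}|\nabla u|$. The gradient does not contribute, since $\nabla^*J_i=0$. By Proposition~\ref{p:CZ} with $q=\bar s$, the $L^1$ norm of the sum is at most $C\eps^{-d}(\|A_mJ_i(0)\|_s+C(m)\eps)$. The ergodic theorem gives $\|A_mJ_i(0)\|_s\to0$. Letting $\eps\to0$ and then $m\to\infty$ proves \eqref{e:energy}.

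\emph{Step 2.} Apply Lemma~\ref{l:ell} and \eqref{e:r1} at $x$ to $u-\psi_{\zeta(x)}$. Combining this with \eqref{e:energy}, $|\nabla\zeta|\les\eps$ and the bound on $\rho_H$, we find
\begin{equation}\label{e:V21}
\eps^{d/2}\|V_H\|_{2,1}\to0.
\end{equation}
Take $\varphi(y)=\xi\cdot y$ on $[-1,1]^d$. By \eqref{e:V21} and Proposition~\ref{p:CZ}, there are points $x_\eps\in B_{1/(2\eps)}$ at which $\|V_H(x_\eps)\|_1\to0$ while $\|\D u(x_\eps)\|_q$ stays bounded. Stationarity, Fatou's lemma and linearity in $\xi$ prove (1).

\emph{Step 3.} By (1) and Proposition~\ref{p:CZ}, $\|V_G\|_{p,q}\les\|G\|_{\ell^p}$ for all $G\in\ell^2$ and all $2\le p,q<\infty$. Interpolating with \eqref{e:V21} proves (2) for the fields $H$ of Step 1. The general case follows from the same bound, because gradients of test functions are dense among gradients in $L^p(\R^d)$.

For (3), take $\varphi$ as in Step 2. By (2), the mean of $\omega*\|\D(u-\psi_\xi)\|_q$ over $B_{1/(2\eps)}$ tends to zero. Translate $H$ so that a minimum point of this function is moved to the origin.
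\end{proof}

\section{Convergence to a Gaussian}\label{s:clt}

\subsection{Martingale increments}
For $F\in L^2$, let $P_eF=\E[F\mid\cF_{\le e}]-\E[F\mid\cF_{<e}]$. Then $P_eF=\E[F-F'\mid\cF_{\le e}]$, where $a'$ is $a$ resampled at $e$. The $P_e$ are mutually orthogonal projections. The identity $F-\E F=\sum_eP_eF$ holds if $F$ depends on finitely many edges, and hence for all $F$. By Burkholder's inequality, for $2\le q<\infty$,
\begin{equation}\label{e:burk}
\|F-\E F\|_q^2\les\sum_e\|F-F'\|_q^2.
\end{equation}

\begin{lem}\label{l:sens}
Let $H,G\in\ell^2$ and $2\le q<\infty$. If $F=\sum G\cdot\nabla u_H$, then
\begin{multline*}
\|F-F'+\cB_e(u_H,u_G)\|_q\\
\les\big((\omega*|\nabla^*H|)(\omega*\|\nabla u_G\|_{2q})+(\omega*|\nabla^*G|)(\omega*\|\nabla u_H\|_{2q})\big)(\ue).
\end{multline*}
If $G$ has finite support and $F=\sum G\cdot\nabla\phi_\xi$, then
\[
\|F-F'+\cB_e(\psi_\xi,u_G)\|_q\les|\xi|\;\omega*|\nabla^*G|(\ue).
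\]
\end{lem}

\begin{proof}
Write $u=u_H$ and $v=u_G$, so that $F=L_G(u)=L_H(v)$. Subtracting $\cE'(u',v)=L_H'(v)$ from $\cE(v,u')=L_G(u')$ gives
\[
F-F'=-(a_e-a_e')\nabla u'(e)\nabla v(e)+(L_G-L_G')(u')+(L_H-L_H')(v).
\]
We average this with the identity in which $H$ and $G$ are exchanged. For the remainders, note that $(L_H-L_H')(w)=\sum_x\nabla^*H(x)\,(Mw-M'w)(x)$ and
\[
|Mw-M'w|(x)\les\1_{|x-\ue|\le\bar R(x)}\sum_{B_{\bar R(x)}(x)}|\nabla w|.
\]
By H\"older's inequality and the tail bound on $R$, for any random $w$,
\begin{equation}\label{e:LL}
\|(L_H-L_H')(w)\|_q\les\big((\omega*|\nabla^*H|)(\omega*\|\nabla w\|_{2q})\big)(\ue).
\end{equation}
This proves the first estimate. The second follows by applying the first to the fields $H_n$ of Proposition~\ref{p:2s}(3), chosen for the exponent $2q$, and letting $n\to\infty$.
\end{proof}

Combining Lemma~\ref{l:sens}, \eqref{e:burk}, \eqref{e:B} and Propositions~\ref{p:CZ} and~\ref{p:2s}(1), we obtain
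\begin{align}
\Big\|\sum G\cdot\nabla u_H-\E\sum G\cdot\nabla u_H\Big\|_q&\les\|H\|_{\ell^{p_1}}\|G\|_{\ell^{p_2}},\label{e:mom1}\\
\Big\|\sum G\cdot\nabla\phi_\xi\Big\|_q&\les|\xi|\,\|G\|_{\ell^2},\label{e:mom2}
\end{align}
for $2<p_1,p_2<\infty$ with $\frac1{p_1}+\frac1{p_2}=\frac12$.

By \eqref{e:mom2}, $\sum G\cdot\nabla\phi_\xi$ extends by continuity to all $G\in\ell^2$, and so does the second part of Lemma~\ref{l:sens}. The extension depends only on $\nabla^*G$, because finitely supported fields are dense among divergence-free fields in $\ell^2$. Taking $G=\nabla(\nabla^*\nabla)^{-1}(\1_x-\1_0)$ gives \eqref{e:growth}. For $d\ge3$, taking $G=\nabla(\nabla^*\nabla)^{-1}\1_x$ defines the stationary centered version of $\phi_\xi(x)$. In all dimensions,
\begin{equation}\label{e:pair2}
\Phi_{\xi,\eps}(g)=\eps^{d/2}\sum H^g_\eps\cdot\nabla\phi_\xi.
\end{equation}

\subsection{Proof of Proposition~\ref{p:clt}}
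Boundedness in $L^2$ follows from \eqref{e:pair}, \eqref{e:pair2}, \eqref{e:mom1} and \eqref{e:mom2}. Let $H=H^f_\eps$, $G=H^g_\eps$, $F=\sum G\cdot\nabla u_H$ and $\Theta_\eps=\bar a^{-2}H\otimes G$. By \eqref{e:B},
\[
\Big\|\cB_e(u_H,u_G)-\sum_{i,j}\Theta_{\eps,ij}(\ue)\,\cB_e(\psi_i,\psi_j)\Big\|_2
\les\big(\|V_H\|_4\|\D u_G\|_4+|H|\,\|V_G\|_4\big)(\ue).
\]
By \eqref{e:H} and Propositions~\ref{p:CZ} and~\ref{p:2s}(2) with $p=q=4$, the $\ell^2$ norm of the right side is $o(\eps^{-d/2})$. The right side in Lemma~\ref{l:sens} has $\ell^2$ norm $O(\eps^{1-d/2})$. Conditioning on $\cF_{\le e}$ and using orthogonality, we get
\begin{equation}\label{e:path}
\mathscr V_\eps(g)=-\eps^{d/2}\sum_e\Theta_\eps(\ue):Z(e)+o(1)\qquad\text{in }L^2.
\end{equation}
The same argument, using Proposition~\ref{p:2s}(2) with $p=2$ and $q=4$, gives \eqref{e:path} for $\Phi_{\xi,\eps}(g)$ with $\Theta_\eps=\bar a^{-1}\xi\otimes G$. In both cases $\Theta_\eps(\fl)$ converges in $L^2(\R^d)$, to $\Theta=\nabla\bar u_f\otimes\nabla\bar u_g$ or to $\Theta=\xi\otimes\nabla\bar u_g$.

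It remains to show that $\eps^{d/2}\sum_e\Theta_\eps(\ue):Z(e)\Rightarrow W(\Theta)$ whenever $\Theta_\eps(\fl)\to\Theta$ in $L^2$. The $Z(e)$ are orthogonal and stationary, so by approximation we may assume that $\Theta\in C_c$ and $\Theta_\eps=\Theta(\eps\,\cdot)$. We then have a finite sum of martingale differences. The largest one tends to zero in $L^4$, and by the ergodic theorem the sum of their squares tends to $\int\Q(\Theta)$ in probability. These are the hypotheses of the martingale central limit theorem \cite[Theorem~3.2]{HH}. Joint convergence follows because \eqref{e:path} is linear in $\Theta_\eps$.\qed

\subsection{Non-degeneracy}\label{s:nondeg}
Suppose that $a_e$ is not deterministic, and let $\xi\ne0$. Subtract the equations for $u=u_{H_n}$ and $u'$, test with $u-u'$, and keep only the edge $e$:
\[
(a\nabla u-a'\nabla u')(e)\,\nabla(u-u')(e)\le(L_{H_n}-L'_{H_n})(u-u').
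\]
Let $y=\nabla\psi_\xi(e)$. Proposition~\ref{p:2s}(3) and \eqref{e:LL} give $(a_ey-a_e'y')(y-y')\le0$ in the limit, and therefore $(a_e+a_e')yy'\ge a_ey^2$. By symmetry between $a_e$ and $a_e'$,
\[
\E\big[(\xi\otimes\xi:Z(e))\arctan a_e\big]=\tfrac12\E\big[(a_e-a_e')(\arctan a_e-\arctan a_e')\,yy'\big].
\]
The integrand on the right is non-negative, and it is positive when $a_e\ne a_e'$ and $a_ey^2>0$. Since $\bar a>0$, this event has positive probability for some edge with $\ue=0$. Hence $\Q(\xi\otimes\xi)>0$.

\section{The contribution of traps}\label{s:traps}

Let $\tau(x)=\sum_y\Gamma(x,y)$, a stationary field with $|T_\eps|\les\tau$. Given $\cT$, the conductances are independent, and $\Gamma(x,\cdot)$ depends only on the open edges touching the hole of $[x]$. No open edge touches two holes.

Let $k=2d$ if $\P(a_e=0)=0$, and $k=1$ otherwise. With $\qq(\sigma)=\P(0<a_e<\sigma)^k$, we have
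\begin{equation}\label{e:pq}
\qq(\sigma/2d)\les\pp(\sigma)\les\qq(\sigma).
\end{equation}

\subsection{Two estimates}

\begin{lem}\label{l:tail}
Let $h_q(t)=\|\P(\tau(0)>t\mid\cT)\|_q$, with $q<\infty$. If $\gamma>0$ and $\pp(\sigma)=o(\sigma^\gamma)$, then $h_q(t)=o(t^{-\gamma})$ as $t\to\infty$. If $\E[\mu(0)^{-1};\mu(0)>0]<\infty$, then $\E[\tau(0)]<\infty$.
\end{lem}

\begin{proof}
Write $R=R(0)$ and let $\sigma\le b$. By the maximum principle and Lemma~\ref{l:geo}(b), $\tau(0)\les R^d\,\Gamma(0,0)$. Here $\Gamma(0,0)$ is the effective resistance between $[0]$ and $\sS$. If $[0]$ is joined to $\sS$ by edges of conductance at least $\sigma$, then $\tau(0)\les R^{2d}/\sigma$.

Otherwise, the cluster of $[0]$ for these edges is contained in its hole. The boundary of this cluster has at least $2d$ edges, all in $B_R$ and of conductance less than $\sigma$, and at least one is open. So $B_R$ contains $k$ weak edges of conductance less than $\sigma$. A union bound gives
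\[
\P(\tau(0)>t\mid\cT)\les R^{dk}\,\bar\qq(CR^{2d}/t),
\]
where $\bar\qq=\qq$ on $(0,b]$ and $\bar\qq=1$ on $(b,\infty)$. The first claim follows from \eqref{e:pq} and dominated convergence. The second follows by integrating in $t$.
\end{proof}

\begin{lem}\label{l:trunc}
Let $T^\Lambda=T_\eps\1_{\tau\le\Lambda}$, let $\chi:\Z^d\to\R$ be deterministic with finite support, and let $S=\sum\chi\,(T^\Lambda-\E T^\Lambda)$. For $2\le q<\infty$,
\[
\|S\|_q\les\varsigma\,\|\chi\|_{\ell^2}+\1_{q>2}\,\Lambda\|\chi\|_{\ell^q},\qquad \varsigma^2:=\int_0^\Lambda t\,h_q(t)\,dt.
\]
\end{lem}

\begin{proof}
We have $\|\E[T^\Lambda(x)^2\mid\cT]\|_q\les\varsigma^2$. Group the terms of $S$ according to the hole containing $[x]$. The groups are independent given $\cT$, and the group of $x$ has at most $CR(x)^d$ terms. Rosenthal's inequality conditionally on $\cT$, or orthogonality when $q=2$, gives
\[
\|S-\E[S\mid\cT]\|_q\les\Big\|\sum_x\chi(x)^2R(x)^d\,\E[T^\Lambda(x)^2\mid\cT]\Big\|_{q/2}^{1/2}+\1_{q>2}\,\Lambda\|\chi\|_{\ell^q}.
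\]
The first term is at most $C\varsigma\|\chi\|_{\ell^2}$.

Next, $\E[T^\Lambda(x)\mid\cT]$ has $L^{2q}$ norm at most $C\varsigma$. By Lemma~\ref{l:geo}(c), resampling $e$ can change it only if $|x-\ue|\le\bar R(x)$. So \eqref{e:burk} gives $\|\E[S\mid\cT]\|_q\les\varsigma\|\omega*|\chi|\|_{\ell^2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}(1)}\label{s:shallow}
The contribution of the traps to $\eps^{-d/2}u_\eps(g)$ is
\[
S_\eps=\eps^{d/2+2}\sum_xg_\eps(x)T_\eps(x).
\]
Let $\Lambda=\eps^{-d/2-2}$, so that $\Lambda^{-\gamma_*}=\eps^d$, and set $\mathsf m_\eps=\E[v_\eps+\eps^2T^\Lambda(\fl)]$. By \eqref{e:T} and Lemma~\ref{l:tail}, $\P(\tau(0)>\Lambda)=o(\eps^d)$. Thus $T_\eps=T^\Lambda$ on the support of $g_\eps$ with probability tending to one. By Lemma~\ref{l:trunc} with $q=2$, and since $\gamma_*<2$, the truncated version of $S_\eps$ has variance at most
\[
\eps^{d+4}\,\eps^{-d}\,o(\Lambda^{2-\gamma_*})=o(1).
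\]
Proposition~\ref{p:clt} now gives the convergence.

If $\E[\tau(0)]<\infty$, then $\eps^{-d/2}|\E u_\eps-\mathsf m_\eps|\les\eps^{2-d/2}\E[\tau(0);\tau(0)>\Lambda]$ uniformly in space. This tends to zero if $d\le4$. If $d\ge5$, then $\gamma_*>1$ and the bound is $\eps^{2-d/2}o(\Lambda^{1-\gamma_*})=o(1)$.\qed

\medskip

If $f$ and $g$ have disjoint supports, then $S_\eps=0$ unless $R(x)\ge c/\eps$ for some $x$ in the support of $g_\eps$. This has vanishing probability, so the centering $\E[v_\eps]$ works without \eqref{e:T}.

\subsection{Proof of Theorem~\ref{t:main}(2)}\label{s:deep}
Since $\pp(\sigma)>0$ for all $\sigma>0$, weak edges occur. Call $x$ a \emph{simple trap} if it has exactly $k$ open edges, all weak, if all its neighbors are in $\sS$, and if $R(x)\le R_0$. For large $R_0$ this event has positive probability: prescribe the types in $B_2(x)$, making every edge that does not touch $x$ regular, and ask for an infinite regular path from $B_2(x)$ using no edge of that box. A simple trap is a hole. If $[y]=x$, then $|y-x|\le R_0$ and
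\[
T_\eps(y)=\mu(x)^{-1}\sum_{z:\,[z]=x}f_\eps(z).
\]

Fix a closed ball of $\R^d$ on which $f$ and $g$ do not vanish. Let $\mathcal X_\eps$ be the set of simple traps $x$ with $\eps x$ in the concentric ball of half the radius. By the ergodic theorem, $|\mathcal X_\eps|\ge c\eps^{-d}$ with probability tending to one. Resample the edges at these traps conditionally on $\cT$, and mark the new objects with a tilde. The new environment has the law of $a$.

Given $\cT$, the variables $X_x=1/\mu(x)-1/\tilde\mu(x)$ are independent and symmetric. For large $t$, \eqref{e:pq} gives
\[
\P(|X_x|>t\mid\cT)\ge\tfrac12\P(1/\mu(x)>2t\mid\cT)\gtrsim\pp\big(\tfrac1{4dt}\big).
\]
Hence, for large $t$ and small $\eps$,
\begin{equation}\label{e:max}
\P\Big(\max_{x\in\mathcal X_\eps}|X_x|>t\Big)\gtrsim1\wedge\eps^{-d}\,\pp\big(\tfrac1{4dt}\big).
\end{equation}
We have $S_\eps-\tilde S_\eps=\Lambda^{-1}\sum_{\mathcal X_\eps}c_xX_x$, with $\cT$-measurable coefficients $|c_x|\ge c_0>0$. By L\'evy's inequality for symmetric summands,
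\[
\P(|S_\eps-\tilde S_\eps|>y)\ge\tfrac12\,\P\Big(\max_{\mathcal X_\eps}|X_x|>y\Lambda/c_0\Big).
\]
As \eqref{e:T} fails, there are $\sigma_n\to0$ with $\pp(\sigma_n)\gtrsim\sigma_n^{\gamma_*}$. Given $y\ge1$, choose $\eps_n$ so that $4dy\Lambda/c_0=1/\sigma_n$. Then \eqref{e:max} gives $\limsup_\eps\P(|S_\eps-\tilde S_\eps|>y)\gtrsim y^{-\gamma_*}$. Since $S_\eps$ and $\tilde S_\eps$ have the same law and $\mathscr V_\eps(g)$ is bounded in $L^2$, for any constants $c_\eps$,
\[
\limsup_{\eps\to0}\P\big(|\eps^{-d/2}u_\eps(g)-c_\eps|\ge y/4\big)\ge cy^{-\gamma_*}-Cy^{-2}.
\]
As $\gamma_*<2$, this excludes a limit law of finite variance.\qed

\section{Tightness in \texorpdfstring{$\Cl$}{local H\"older spaces}}\label{s:tight}

Write $g_{\lambda,z}=\lambda^{-d}g((\cdot-z)/\lambda)$. We use the following consequence of the criterion of \cite{FM}. Let $\beta<0$, and suppose that for every $g\in C_c(\R^d)$ and all large $q$,
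\begin{equation}\label{e:crit}
\|X_\eps(g_{\lambda,z})\|_q\les\lambda^\beta,
\end{equation}
uniformly in $\eps,\lambda\in(0,1]$ and locally uniformly in $z$. Then $(X_\eps)$ is tight in $\Cl$ for every $\alpha<\beta$.

For $\lambda<\eps$, the cell averages of $g_{\lambda,z}$ obey the same size and support bounds as for $\lambda=\eps$. We may therefore assume $\lambda\ge\eps$ below.

\subsection{Proof of Proposition~\ref{p:tight}}
Let $G$ be the field $H^{g_{\lambda,z}}_\eps$. When $d=2$, we first subtract $g_0\int g$ from $g_{\lambda,z}$, in accordance with our normalization. Then $|G(x)|\les(\lambda+|\eps x-z|)^{1-d}$. When $d=2$, we also have $|G(x)|\les|\eps x|^{-2}$ for large $|\eps x|$. Hence, for $p\ge2$,
\[
\eps^{d/p}\|G\|_{\ell^p}\les\lambda^{1-d+d/p}(1+|\log\lambda|).
\]
Insert this in \eqref{e:mom2}, and in \eqref{e:mom1} with $p_2$ close to $2$. By \eqref{e:pair} and \eqref{e:pair2}, both families satisfy \eqref{e:crit} for every $\beta<1-\frac d2$.\qed

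\medskip

Together with Proposition~\ref{p:clt}, this completes the proof of Theorem~\ref{t:cor}.

\subsection{Proof of Theorem~\ref{t:main}(3)}
Let $\alpha<\alpha_0$. Choose $\gamma_*<\gamma_1<\gamma<\gamma_0\wedge d$ such that $\alpha<\beta:=2-\frac d2-\frac d{\gamma_1}$. Then $\beta<0$ and $\vartheta:=\beta+d>0$. Let $\Lambda_1=\eps^{-d/\gamma_1}$, and keep $\Lambda=\eps^{-d/\gamma_*}$.

By Lemma~\ref{l:tail}, $T_\eps=T^{\Lambda_1}$ on $B_{C/\eps}$ with probability tending to one, for every $C$. The two truncations give the same centering up to
\[
\eps^{2-d/2}\,\E[\tau(0);\Lambda_1<\tau(0)\le\Lambda]\les\eps^{2-d/2}|\log\eps|\,(\Lambda_1^{1-\gamma}+\Lambda^{1-\gamma})\to0.
\]
So it suffices to check \eqref{e:crit} for $X_\eps=\eps^{2-d/2}(T^{\Lambda_1}-\E T^{\Lambda_1})(\fl)$.

In Lemma~\ref{l:trunc}, we have $\varsigma\les\Lambda_1^{1-\gamma_1/2}=\Lambda_1\eps^{d/2}$ if $\gamma_1<2$, and $\varsigma\les1$ otherwise. The cell averages $\chi$ of $g_{\lambda,z}$ satisfy $\|\chi\|_{\ell^q}\les\lambda^{-d}(\lambda/\eps)^{d/q}$. Since $\eps^{d/2+2}\Lambda_1=\eps^\vartheta$, we get, for $q\ge2\vee(d/\vartheta)$ and $\eps\le\lambda\le1$,
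\[
\|X_\eps(g_{\lambda,z})\|_q\les(\eps^2+\eps^\vartheta)\lambda^{-d/2}+\eps^{\vartheta-d/q}\lambda^{d/q-d}\les\lambda^\beta.
\]
With Proposition~\ref{p:tight} and part (1), this proves convergence in $\Cl$.

Now let $\gamma_0<d$ and $f\ne0$. It is enough to consider $\alpha_0<\alpha<1-\frac d2$. Choose $\gamma>\gamma_0$ with $2-\frac d2-\frac d\gamma<\alpha$, and $\sigma_n\to0$ with $\pp(\sigma_n)\ge\sigma_n^\gamma$. Use the resampling of Section~\ref{s:deep} with $g=f$ and $\eps=\sigma_n^{\gamma/d}$. By \eqref{e:max}, with probability bounded below, some $x\in\mathcal X_\eps$ has $|X_x|\gtrsim\eps^{-d/\gamma}$.

The function $T_\eps-\tilde T_\eps$ is then at least $c\eps^{-d/\gamma}$ in absolute value at $x$, and it vanishes at the neighbors of $x$. Test it against a bump of mean zero at scale $\eps$, supported in the cell of $x$ and an adjacent cell. This shows that a fixed local $\mathcal C^\alpha$ seminorm of $\eps^{2-d/2}(T_\eps-\tilde T_\eps)(\fl)$ is at least $c\eps^{2-d/2-d/\gamma-\alpha}$, which diverges. So no centering makes the trap field tight. Since $\mathscr V_\eps$ is tight, no centering makes $\eps^{-d/2}u_\eps$ tight either.\qed

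\appendix

\section{Technical lemmas}

We use two standard facts. For the first, consider Bernoulli bond percolation with parameter above $p_c(d)$, and call a vertex \emph{$n$-long} if it is connected to a vertex at distance $n$. Let $\mathsf U_n(x)$ be the event that every vertex of $B_{20n}(x)$ is within distance $n$ of a $2n$-long vertex, and that any two $n$-long vertices of $B_{21n}(x)$ are connected inside $B_{40n}(x)$. Then
\begin{equation}\label{e:perc}
\P(\mathsf U_n(x))\ge1-Ce^{-cn};
\end{equation}
see \cite{PP} and \cite[Chapters~7 and~8]{Gr}. The second fact is that, if $D\subset\Z^d$ is finite and connected, then its vertices adjacent to the infinite component of $\Z^d\setminus D$ form a $*$-connected set \cite{DP,Ti}.

\begin{proof}[Proof of Lemma~\ref{l:geo}]
\emph{Step 1.} We show that, for small $b$, the pocket of $0$ reaches distance $n$ with probability at most $Ce^{-cn}$. Call $z\in\Z^d$ \emph{good} if $\mathsf U_L(Lz)$ holds for the open edges, and all open edges of $B_{40L}(Lz)$ are regular. These events have a range of dependence that does not depend on $L$. By \eqref{e:perc}, their probability is as close to one as we wish if we take $L$ large and then $b$ small. The $L$-long vertices near two adjacent good sites are joined by regular paths. So if $z$ is in an infinite cluster of good sites, every open edge at an $L$-long vertex of $B_L(Lz)$ is sound.

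Suppose that a path of open, unsound edges joins $0$ to distance $n\ge2L$. All its vertices $y$ are $L$-long. The sites $\lfloor y/L\rfloor$ thus form a connected set that meets no infinite good cluster. Let $D$ be the union of this set, the good clusters that meet it, and their neighbors. Then $D$ is finite and connected, and every site of $D$ with a neighbor outside $D$ is bad. By the second fact above, there is a $*$-connected set of $m\ge n/L-1$ bad sites within distance $m$ of the origin. A Peierls estimate gives the claim.

\emph{Step 2.} From now on, ``long'' refers to regular edges. Let $\mathsf G_n(x)$ be the event that $\mathsf U_n(x)$ holds for the regular edges, and that every open path from a vertex $y\in B_{20n}(x)$ to distance $n$ from $y$ contains a regular edge with an $n$-long endpoint. It is determined by the types in $B_{40n}(x)$. By \eqref{e:perc} and Step 1, it has probability at least $1-Ce^{-cn}$.

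Let $n_x$ be the least power of two such that $\mathsf G_n(x)$ holds for all powers of two $n\ge n_x$, and set $R(x)=64n_x$. Then (a) holds with $\mathsf B_k(x)$ the complement of $\mathsf G_{2^{k-7}}(x)$ for $k\ge7$, and $\mathsf B_6(x)$ the whole space.

Let $n\ge n_x$ be a power of two. Each $n$-long vertex of $B_{21n}(x)$ is connected to a $2n$-long vertex of $B_n(x)$. By iteration, the $n$-long vertices of $B_{21n}(x)$ are exactly its vertices in $\sS$. Consequently each $y\in B_{20n}(x)$ is within distance $n$ of $\sS$, and its pocket lies in $B_n(y)$. A vertex is in $\sC$ exactly when its pocket meets $\sS$. For $y\in B_{10n}(x)$, it follows that $|[y]-y|\le2n$, that the pocket of $[y]$ lies in $B_{3n}(y)$, and that $[y]$, its pocket and its hole are determined by the types in $B_{40n}(x)$.

If $y\notin B_{10n_x}(x)$, take the least power of two $n$ with $y\in B_{10n}(x)$. Then $n>n_x$ and $|[y]-x|>5n-2n>3n_x$, so $y\notin O(x)$. This proves (b). For (c), apply the previous paragraph to both environments with $n=n_x\vee n_x'$.
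\end{proof}

In the remaining proofs, $s^*$ is the Sobolev exponent, $\frac1{s^*}=\frac1s-\frac1d$. Note that $\frac1{\bar s}=\frac12(\frac1s+\frac1{s^*})$.

\begin{proof}[Proof of Lemma~\ref{l:dc}]
Since $\bar s<s^*$, Rellich's theorem shows that, after subtracting constants, $m^{-1}w_m(\lfloor m\,\cdot\rfloor)$ converges in $L^{\bar s}_{\mathrm{loc}}$ to some $w$ with $\nabla w=P$. For a test function $\eta$, let $\eta_m=\eta(\cdot/m)$. The rescalings of $m\nabla^*(\eta_mJ_m)$ are bounded in $L^s$, and converge weakly to $-\nabla\cdot(\eta J)$. Hence
\[
m^{-d}\sum\eta_m\nabla w_m\cdot J_m=m^{-d}\sum w_m\nabla^*(\eta_mJ_m)\to-\int w\,\nabla\cdot(\eta J).
\]
One of $w$ and $J$ is smooth, so the limit is $\int\eta\,P\cdot J$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:cacc}]
Take $x=0$, and a cutoff $\eta\ge0$ equal to $1$ on $B_\ell$ and to $0$ outside $B_{2\ell}$, with $|\nabla\eta|\les1/\ell$. For any constant $c$,
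\[
E_\ell(w;0)^2\le\ell^{-d}\sum(w-c)\nabla^*(\eta\,a\nabla w)\les\ell^{-1}\av{w-c}_{\bar s,B_{3\ell}}N_{4\ell}(w;0).
\]
For a suitable $c$, the Sobolev inequality gives $\av{A_mw-c}_{\bar s,B_{3\ell}}\les\ell\av{\nabla A_mw}_{s,B_{3\ell}}$. Moreover,
\[
\av{w-A_mw}_{s,B_{3\ell}}\les m\av{\nabla w}_{s,B_{4\ell}},\qquad \av{w-A_mw}_{s^*,B_{3\ell}}\les\ell\av{\nabla w}_{s,B_{4\ell}}.
\]
By interpolation, $\ell^{-1}\av{w-A_mw}_{\bar s,B_{3\ell}}\les K^{-1/2}N_{4\ell}(w;0)$. We conclude with Young's inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:screen}]
With probability tending to one, $R\le n/10$ throughout $B_{4n}$. Assume this. Let $0\le\eta\le1$ vanish on $B_{2n}$, equal $1$ outside $B_{3n}$, and satisfy $|\nabla\eta|\les1/n$. Let $D=\{\frac32n\le|y|\le\frac72n\}$, let $c$ be the mean of $Mw$ over $D$, and set
\[
\hat w=c+(\eta\circ\pi)(w-c).
\]
Then $\hat w=c$ on $B_n$ and $\hat w=w$ outside $B_{4n-1}$. If $\eta\circ\pi$ changes across an open edge $e$, then $e$ is sound and $\ue\in D$. For such an edge, $a_e\le1/b$, $w(\ue)=Mw(\ue)$, and the change is at most $CR(\ue)/n$. Hence
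\[
\cE(\hat w;\bA_n)\le2\,\cE(w;\bA_n)+Cn^{d-2}\av{R}_{4d,D}^2\,\av{Mw-c}_{\bar s,D}^2.
\]
For $y\in D$, all edges of $B_{R(y)}(y)$ are in $\bA_n$. The Sobolev inequality on $D$, Lemma~\ref{l:ell} and the computation behind \eqref{e:r2} give
\[
\av{Mw-c}_{\bar s,D}\les n\av{\nabla Mw}_{s,D}\les n^{1-d/2}\,\cE(w;\bA_n)^{1/2}\sum_k4^{kd}X_{k,4n}(0).
\]
So $\bA_n$ is screening with the constant $2+C\av{R}^2_{4d,D}\big(\sum_k4^{kd}X_{k,4n}(0)\big)^2$. The expectation of this constant is bounded in $n$, and Markov's inequality gives the first claim.

Fix $\theta=\frac12$. By independence, almost surely $\bA_n$ is $\kappa$-screening for arbitrarily large $n$. Let $w$ be harmonic on $\sC$ with finite energy, and extend it by zero. For these $n$, testing with $w-\hat w$ gives $\cE(w;B_{4n})\le\sqrt\kappa\,\cE(w;\bA_n)$. The right side tends to zero, so $\cE(w)=0$.
\end{proof}

\end{document}
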